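\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\question}[2]{\begin{center}\fbox{\parbox{0.85\textwidth}{\centering\textbf{Question #1:} \emph{#2}}}\end{center}}

\title{Cell-Probe Lower Bounds for Independent Range Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a set $X$ of $n$ points, a range sampling query specifies a range $q$ and an integer $k$, and asks for $k$ independent uniform points of $X\cap q$. Since the work of Hu, Qiao, and Tao (PODS 2014), the benchmark for this problem has been linear space with $O(\log n+k)$ query time. It has been reached for intervals and for three-dimensional halfspaces, but not for axis-parallel rectangles or triangles in the plane. Known cell-probe lower bounds do not explain this: they fit inside the additive term, and they leave open that many samples can be produced together more cheaply than one at a time.

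We show that the benchmark is unattainable in both cases. Our bounds are unconditional and concern static structures that make $t_0+tk$ probes in expectation.
\begin{itemize}
\item For rectangles, query time $O(\log^{O(1)}n+k)$ requires $n\log^{\Omega(1)}n$ words. This matches the upper bound of $O(n\log^\epsilon n)$ words. With linear space and constant $t$, the additive term must be $n^{\Omega(1)}$.
\item For triangles, the same query time requires $n^{1+\Omega(1)}$ words. If every sample must be uniform given all earlier random choices, then near-linear space and constant $t$ force $t_0\ge\sqrt n/\log^{O(1)}n$. Partition trees are thus optimal among such structures, up to polylogarithmic factors.
\end{itemize}
The main tool is a direct-sum argument that isolates $O(t)$ probes responsible for one sample, however the probes for different samples are combined.
\end{abstract}

\section{Introduction}

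In \emph{independent range sampling}, we store a set $X$ of $n$ points so that, given a range $q$ and an integer $k$, we can return $k$ points drawn independently and uniformly from $X\cap q$. The answers to different queries must also be independent. Such queries let a user estimate statistics of a result that is too large to list, and they have become a standard topic in databases and computational geometry~\cite{HQT14,AW17,AP19,XPML21}; see Tao~\cite{Tao22} for a survey.

Query times for this problem have the form $t_0+tk$, where $t_0$ is the cost of locating the range and $t$ is the cost of one sample. Hu, Qiao, and Tao~\cite{HQT14} achieved $O(n)$ space and $O(\log n+k)$ time for intervals, even under updates. Afshani and Wei~\cite{AW17} obtained the same bounds for static sets and halfspaces in $\mathbb R^3$.

For axis-parallel rectangles in the plane, all known solutions fall short of this. A $k$d-tree uses linear space but takes $O(\sqrt n+k)$ time, and a range tree of polynomial fan-out lowers the additive term only to $O(n^\epsilon)$. Time $O(\log n+k)$ is possible with $O(n\log^\epsilon n)$ words, using the \emph{ball inheritance} structure of Chan, Larsen, and P\u{a}tra\c{s}cu~\cite{CLP11}, which converts a position in a range-tree node into a point.

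Gr{\o}nlund and Larsen~\cite{GL16} proved that ball inheritance in constant time needs $n\log^{\Omega(1)}n$ words. As they point out, this constrains only structures that decode their output one point at a time. A structure might decode many points in a batch, or avoid range trees altogether. This leads to our first question.

\question{1}{Can one sample from planar rectangles in linear space\\ and $O(\log^{O(1)}n+k)$ time?}

For triangles, a partition tree~\cite{Chan12} gives linear space and $O(\sqrt n+k)$ time. Polynomial lower bounds for triangle reporting are known on a pointer machine~\cite{CR96,AC23}. In the cell-probe model, by contrast, the best lower bounds for explicit static problems with linear space and one-word answers are logarithmic~\cite{Lar12}. Such a bound is absorbed by an additive term of $O(\log n)$.

\question{2}{Does sampling from triangles in near-linear space,\\ at constant cost per sample, need a polynomial additive term?}

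\paragraph{Our Results}
We answer Question 1 negatively and Question 2 affirmatively. A \emph{$(t_0,t)$-sampler} is a static cell-probe structure that answers each query with at most $t_0+tk$ probes in expectation. Its output may differ from the ideal distribution by $1/10$ in total variation. It has \emph{overhead} $s\ge1$ if it occupies $sn\log n$ bits. Section~\ref{sec:prelim} gives the details. Throughout, $n$ is a sufficiently large power of two.

\begin{theorem}[Rectangles]\label{th:rect}
Every $(t_0,t)$-sampler of overhead $s$ for axis-parallel rectangles and $n$ points in $[0\dd n)^2$ satisfies
\[
 \log(2t_0)\ \ge\ \frac{\log n}{(2ts)^{O(t)}}.
\]
\end{theorem}

For polylogarithmic $t_0$, this gives
\[
 t=\Omega\left(\frac{\log\log n}{\log(s\log\log n)}\right),
\]
which is optimal for every $s\ge(\log\log n)^2$ (Proposition~\ref{pr:upper}). In particular, constant $t$ requires $s=\log^{\Omega(1)}n$. If both $s$ and $t$ are constant, the theorem gives $t_0=n^{\Omega(1)}$.

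\begin{theorem}[Triangles]\label{th:tri}
Every $(t_0,t)$-sampler of overhead $s$ for triangles and $n$ points in $[0\dd n^2)^2$ satisfies
\[
 t=\Omega\left(\frac{\log n}{\log(t_0s\log n)}\right).
\]
\end{theorem}

Thus constant $t$ forces $t_0s=n^{\Omega(1)}$. We determine the exponent of $t_0$ for \emph{online} samplers, in which each sample is uniform conditioned on the random choices made for the previous ones. An online sampler may keep an arbitrary state and amortize its probes. Every structure that first locates the range and then repeats one sampling routine with fresh randomness is online.

\begin{theorem}[Triangles, online samplers]\label{th:online}
Every online $(t_0,t)$-sampler of overhead $s$ for triangles and $n$ points in $[0\dd n^2)^2$ satisfies
\[
 t_0\ \ge\ \frac{\sqrt n}{(s\log n)^{O(t)}}.
\]
\end{theorem}

We do not know whether Theorem~\ref{th:online} holds for all samplers. Our proofs also rely on the samples being independent, so they do not give lower bounds for ordinary range reporting.

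\paragraph{Applications}
Short reductions carry the theorems over to three other problems.

\begin{corollary}\label{cor:app}
The following hold for cells of logarithmic size.
\begin{enumerate}
\item Listing the points of a query rectangle in uniformly random order, with the first $k$ produced in $O(\log^{O(1)}n+k)$ expected time, requires $n\log^{\Omega(1)}n$ words.
\item An index for binary texts of length $L$ that samples $k$ occurrences of a pattern $P$ in $O(|P|+\log^{O(1)}L+k)$ expected time requires $L\log^{\Omega(1)}L$ bits.
\item Theorems~\ref{th:tri} and~\ref{th:online} hold for halfspaces and $n$ points in $[0\dd n^4)^5$.
\end{enumerate}
\end{corollary}

\paragraph{Related Work}
Hu, Qiao, and Tao~\cite{HQT14} proved a lower bound for one-dimensional sampling in external memory. Afshani and Phillips~\cite{AP19} proved a conditional bound for exact weighted sampling with worst-case time in a restricted decision-tree model. We are not aware of an earlier cell-probe bound that excludes $O(\log n+k)$ time in linear space for rectangles or triangles. For rectangle reporting, superlinear space is necessary on a pointer machine~\cite{Chaz90}. Kempa and Kociumaka~\cite{KK26} proved a lower bound for retrieving one specified suffix array entry; in Corollary~\ref{cor:app}(2), the index chooses the occurrences itself and may decode them together.

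We build on cell sampling~\cite{PTW10,Lar12} and on probe elimination with published cells~\cite{PT06}. The closest work is~\cite{GL16}. From it we take the idea that queries with a common answer cannot agree on a cell without learning something about the input. Lemma~\ref{lm:gaps} and Section~\ref{sec:graphs} recast their elimination argument. The direct-sum argument of Section~\ref{sec:general} is new. It uses the chain rule as in information complexity~\cite{CSWY01}, compression by sampling~\cite{JRS03}, and a planting argument of the kind used to prove the spread lemma~\cite{MNSZ22}.

\paragraph{Organization of the Paper}
Section~\ref{sec:prelim} defines the model, Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:tools} collects two tools. Section~\ref{sec:schemes} converts samplers into small forests of probes. Section~\ref{sec:graphs} turns these forests into sparse graphs with short descriptions. Section~\ref{sec:bounds} derives the results above.

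\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Definitions}
We write $[a\dd b]$, $[a\dd b)$, and $(a\dd b]$ for intervals of integers, and $[m]$ for $[1\dd m]$. Logarithms, entropy $H$, and mutual information $I$ are in base two. A \emph{$p$-sample} of a set includes each element independently with probability $p$. For a sequence $B$, we let $B_{<\tau}=(B_1,\dots,B_{\tau-1})$.

\subsection{Model of Computation}
We work in the cell-probe model. Each input $X$ is mapped to a memory of $S\ge n$ cells of $w\ge\log S$ bits, and the overhead is $s=Sw/(n\log n)$. A query algorithm reads cells adaptively and computes for free. It does not modify the memory or keep information between queries. Its random choices come from a \emph{seed} $\omega$, an infinite string of fair bits drawn afresh for every query.

\begin{definition}[Sampler]
Let $t_0,t$ be positive integers. A structure is a \emph{$(t_0,t)$-sampler} if, for every input $X$, range $q$ with $X\cap q\ne\emptyset$, and $k\ge1$, the query $(q,k)$ makes at most $t_0+tk$ probes in expectation, and its output is within total variation distance $1/10$ of the uniform distribution on $(X\cap q)^k$.
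\end{definition}

\begin{definition}[Online sampler]
A sampler is \emph{online} if its seed consists of independent parts $\omega_1,\dots,\omega_k$ and it runs in $k$ stages as follows. Stage $j$ uses no randomness other than $\omega_1,\dots,\omega_j$, may use everything read earlier, and ends by returning the $j$th sample. Conditioned on $\omega_{<j}$, this sample is uniform on $X\cap q$.
\end{definition}

\section{Technical Overview}\label{sec:overview}

Our hard inputs consist of independent random points. The hard ranges form $K$ layers, each of which partitions the points into groups of about $M$. Every point thus lies in $K$ ranges.

\paragraph{One Sample at a Time}
Suppose first that each of these ranges finds the point by a separate sequence of $O(t)$ probes. Publish a random $p$-fraction of the memory, where $p$ is small enough that little is revealed about $X$. If $K\ge(1/p)^{\Omega(t)}$ with a large enough constant, then many of the sequences can be followed through the published cells until two of them reach the same address or the point itself. Such a meeting tells us that two ranges may share a point. We obtain a sparse graph of candidate pairs that is correct too often for the length of its description. This contradicts the randomness of $X$.

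\paragraph{Batches}
A general sampler need not have separate sequences. Each of its $T=O(tk)$ probes may depend on all $k$ samples, and a run lies in the published cells with probability as small as $p^T$. We therefore give every address one of $C$ random colors at each step, and record the colors that the run visits. This record, called a \emph{context}, has $O(T\log C)$ bits. By independence, it carries only $O(t\log C)$ bits about a typical sample $y$.

A step whose color is easy to guess from $y$ contributes $\Omega(\log C)$ of these bits, so only $O(t)$ steps are of this kind. They become the probes for $y$. At the other steps, the color is so unpredictable that we can assume it to be one of the published colors. Knowing the context, we can then simulate all seeds consistent with it at once. Finally, a context says little about $y$, so a few contexts serve most points of a range. We publish them, which is affordable when $M$ is large.

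\section{Tools}\label{sec:tools}

\subsection{Information Inequalities}
We use two standard facts. The relative entropy of $P$ with respect to $Q$, in nats, is at most the variance under $Q$ of the density $P/Q$. If it is at most $\delta$, then $P$ and $Q$ are within total variation distance $\sqrt{\delta/2}$ (Pinsker's inequality).

\begin{lemma}\label{lm:info}
Let $\iota$ be an integrable random variable with $\E[2^{-\iota}]\le1$.
\begin{enumerate}
\item If $\iota\ge b$ on an event $\mathcal E$, then $\E[\iota]\ge(b-\log e)\Pr[\mathcal E]$.
\item For every $b>0$, we have $\Pr[\iota>b]\le(\E[\iota]+1)/b$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\iota\ge(1-2^{-\iota})\log e$. Hence the complement of $\mathcal E$ contributes at least $-\Pr[\mathcal E]\log e$ to $\E[\iota]$, which proves the first claim. Since $\max(-\iota,0)\le2^{-\iota}$, we also have $\E[\max(\iota,0)]\le\E[\iota]+1$. The second claim follows by Markov's inequality.
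\end{proof}

The hypothesis holds whenever $\iota=\log(P(x)/Q(x))$ with $x$ drawn from $P$, also if $P$ and $Q$ are conditional distributions.

\subsection{Sequences That Meet}
Consider $m$ sequences $(c_{u,1},\dots,c_{u,d})$ of symbols, indexed by $u\in[m]$. Let $W_1,\dots,W_d$ be independent $p$-samples of the symbols. Sequence $u$ \emph{survives $r$ rounds} if $c_{u,i}\in W_i$ for all $i\le r$. Sequences $u$ and $v$ \emph{meet} if both survive $d$ rounds, or if, for some $r\in[d]$, both survive $r-1$ rounds and $c_{u,r}=c_{v,r}$. An index $g\in[1\dd m)$ is \emph{bridged} if some $u\le g$ meets some $v>g$.

\begin{lemma}\label{lm:gaps}
The expected number of bridged indices is at least $\frac34m-3(14/p)^d$.
\end{lemma}
\begin{proof}
Let $f_r(g)$ be the largest $u\le g$ that survives $r$ rounds, or $0$ if there is none. Thus $f_0(g)=g$. Let $j_r(g)$ be the number of distinct symbols $c_{u,r}$ among the sequences $u\in(f_r(g)\dd g]$ that survive $r-1$ rounds. We proceed in three steps.
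\begin{enumerate}
\item \emph{The numbers $j_r(g)$ are usually small.} Fix $W_{<r}$ and scan the sequences that survive $r-1$ rounds from $g$ downwards. Each new $r$th symbol belongs to $W_r$ with probability $p$, and $j_r(g)$ counts the failures before the first success. Hence $\E[j_r(g)]\le1/p$. Call $g$ \emph{light} if $\sum_rj_r(g)\le4d/p$. Each $g$ is light with probability at least $3/4$.

\item \emph{An unbridged $g$ is determined by $(f_d(g),j_1(g),\dots,j_d(g))$.} Let $g<g'$ be unbridged with $f_d(g)=f_d(g')$. Choose $r$ such that $f_r(g)=f_r(g')$ and $f_{r-1}(g)\ne f_{r-1}(g')$. Every symbol counted by $j_r(g)$ is counted by $j_r(g')$. Moreover, some $v\in(g\dd g']$ survives $r-1$ rounds. Its symbol $c_{v,r}$ is counted by $j_r(g')$, but not by $j_r(g)$, because $g$ is unbridged. Hence $j_r(g')>j_r(g)$.

\item \emph{Few light indices are unbridged.} If $g$ is unbridged, then $f_d(g)$ is either $0$ or the last sequence that survives $d$ rounds. So the number of light unbridged indices is at most
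\[
 2\binom{\lfloor4d/p\rfloor+d}{d}\le2\bigl(e(4/p+1)\bigr)^d\le2(14/p)^d.
\]
\end{enumerate}
At least $\frac34(m-1)$ indices are light in expectation, and the claim follows.
\end{proof}

\section{Reducing Samplers to Search Schemes}\label{sec:schemes}

\subsection{Search Schemes}
We fix a sampler, and with it the memory of every input.

\begin{definition}[Search scheme]\label{def:scheme}
A \emph{search scheme} with parameters $(m,p,A,N,d)$ has three components.
\begin{enumerate}
\item A random variable $\xi$, independent of the input, which determines a set $W_0\subseteq[S]$ of addresses with $\E|W_0|\le pS$.
\item For every input $X$, range $q$, and value of $\xi$, an \emph{advice} string of $A$ bits.
\item A deterministic procedure that is given $q$, $\xi$, the advice, and the contents of the cells in $W_0$, and that defines a rooted forest. Nodes are labeled by addresses or points, and nodes labeled by points are leaves. The procedure computes the roots with no further information. It computes the children of a node from the contents of the cells labeling that node and its ancestors.
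\end{enumerate}
On the memory of $X$, the forest must have at most $N$ nodes and at most $d$ addresses on each path from a root. We say that $q$ \emph{finds} the points labeling its forest. Whenever $1\le|X\cap q|\le m$, the expected fraction of $X\cap q$ found by $q$ must be at least $2/3$.
\end{definition}

In both constructions below, one advice string is reserved for the empty forest. We use it when $X\cap q$ is empty or has more than $m$ points. We also use the inequality $1-e^{-4u}\ge0.98u$, which holds for $u\in[0,1]$ by concavity.

\subsection{Online Samplers}

\begin{proposition}\label{pr:online}
For all $m\ge1$ and $p\in(0,1]$, an online $(t_0,t)$-sampler has a search scheme with $A=O(tt_0w)$, $N=O(tm)$, and $d=40t$.
\end{proposition}
\begin{proof}
Set $k=t_0$ and $W_0=\emptyset$. Let $\xi$ consist of a uniform $j\in[k]$, seeds $\omega_{<j}$, and $4m$ independent choices of $\omega_j$. The advice lists the contents read before stage $j$. If there are more than $40tk$ of them, we use the empty forest. Otherwise the forest has one path for each choice of $\omega_j$. The path follows stage $j$ for at most $d$ probes, and it ends with the sample if the stage has finished.

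The whole query makes at most $2tk$ probes in expectation, so stage $j$ makes at most $2t$. Each of the two limits is therefore exceeded with probability at most $1/20$. Given $j$ and $\omega_{<j}$, let $u(z)/|X\cap q|$ be the probability that both limits hold and stage $j$ returns $z$. The sampler is online, so $u(z)\le1$. The point $z$ is found with probability at least $1-e^{-4u(z)}\ge0.98u(z)$. For uniform $z\in X\cap q$, we have $\E[u(z)]\ge0.9$, which proves the claim.
\end{proof}

\subsection{Arbitrary Samplers}\label{sec:general}

\begin{theorem}\label{th:direct-sum}
Let $m\ge1$, $p\in(0,1]$, and $\Lambda=2tt_0/p$. Every $(t_0,t)$-sampler has a search scheme with $A=\Lambda^{O(t)}w$, $N=\Lambda^{O(t)}m$, and $d=11000t$.
\end{theorem}

The proof occupies the rest of this section. Set
\[
 k=t_0,\qquad T=100tk,\qquad \gamma=p/T,\qquad C=\lceil10^4T^2/p\rceil^4,\qquad \theta=C^{-1/4}.
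\]
Note that $T,C\le\Lambda^{O(1)}$ and $T\theta/\gamma\le10^{-4}$. Let $h_1,\dots,h_T\colon[S]\to[C]$ be uniformly random colorings, and let $\Gamma_1,\dots,\Gamma_T$ be $\gamma$-samples of $[C]$, all independent. We take
\[
 \xi=(h,\Gamma),\qquad W_0=\{a\in[S]:h_\tau(a)\in\Gamma_\tau\text{ for some }\tau\in[T]\}.
\]
Then $\E|W_0|\le T\gamma S=pS$.

Fix $X$ and $q$ with $1\le|X\cap q|\le m$. Run the query $(q,k)$ with seed $\omega$ for exactly $T$ probes. A shorter run is padded with probes to cell $1$, and a longer run is stopped and returns $\bot$ for every sample. Let $a_1,\dots,a_T$ be the addresses and $o=(o_1,\dots,o_k)$ the output. The run is stopped with probability at most $0.02$. We can therefore couple $\omega$ with a uniform $Z\in(X\cap q)^k$ so that
\begin{equation}\label{eq:couple}
 \Pr[o\ne Z]\le0.12.
\end{equation}
The pair $(\omega,Z)$ is independent of $\xi$.

\subsubsection{Contexts and Special Steps}
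We define sets $B_1,\dots,B_T\subseteq[S]$ by induction. Let $\mu_\tau$ be the conditional distribution of $a_\tau$ given $(h,B_{<\tau})$. An address $a$ is \emph{frequent} at step $\tau$ if $\mu_\tau(a)>1/C$. Partition $[S]$ into \emph{blocks}: each frequent address forms its own block, and the remaining addresses are grouped by their color under $h_\tau$. Blocks of the second kind are called \emph{colored}. Let $B_\tau$ be the block containing $a_\tau$. The sequence $B=(B_1,\dots,B_T)$ is the \emph{context} of the run.

By induction, $B_{<\tau}$ depends only on $\omega$ and $h_{<\tau}$. Consequently, the conditional distribution of $(\omega,Z)$ given $(h,B_{<\tau})$ does not depend on $h_\tau,\dots,h_T$.

Each partition has at most $2C$ blocks, and the $Z_j$ are independent given $h$. Hence
\[
 \sum_{j=1}^kI(B;Z_j\mid h)\le I(B;Z\mid h)\le H(B\mid h)\le T\log(2C).
\]
Fix an index $j$ such that $y:=Z_j$ satisfies
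\begin{equation}\label{eq:info}
 I(B;y\mid h)\le100t\log(2C).
\end{equation}
Let $\nu_\tau$ be the conditional distribution of $a_\tau$ given $(h,B_{<\tau},y)$. We call step $\tau$
\begin{itemize}
\item \emph{special} if $B_\tau$ is colored and $\nu_\tau(B_\tau)\ge\theta$;
\item \emph{crowded} if $\mu_\tau(B_\tau\setminus\{a_\tau\})>\theta^2/2$ or $\nu_\tau(B_\tau\setminus\{a_\tau\})>\theta/2$.
\end{itemize}
Let $E$ be the set of special steps. Whether $\tau\in E$ is determined by $(h,B_1,\dots,B_\tau,y)$.

\begin{lemma}\label{lm:special}
The expected number of crowded steps is at most $0.01$, and $\E|E|\le501t$.
\end{lemma}
\begin{proof}
Conditioning on $(\omega,Z,h_{<\tau})$ fixes $\mu_\tau$, $\nu_\tau$, and $a_\tau$. Every other address then belongs to $B_\tau$ with probability at most $1/C=\theta^4$. By Markov's inequality, step $\tau$ is crowded with probability at most $2\theta^2+2\theta^3$. The first claim follows since $4T\theta^2\le0.01$.

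Let $\iota_\tau=\log(\nu_\tau(B_\tau)/\mu_\tau(B_\tau))$. By the chain rule, $I(B;y\mid h)=\sum_\tau\E[\iota_\tau]$. If $\tau$ is special and not crowded, then $\mu_\tau(B_\tau)\le1/C+\theta^2/2\le\theta^2$, and so $\iota_\tau\ge\frac14\log C$. Our choice of $C$ gives $\frac14\log C-\log e\ge\frac15\log(2C)$. By Lemma~\ref{lm:info}(1) and~\eqref{eq:info}, the expected number of such steps is at most $500t$.
\end{proof}

\subsubsection{The Forest of a Context}
We describe a context by listing, for each step, the frequent addresses with their contents, together with the address or color that identifies $B_\tau$. This takes $O(TCw)$ bits and, given $h$, determines the blocks.

A set $F\subseteq[T]$ is \emph{admissible} for $B$ and $(h,\Gamma)$ if $|F|\le d$ and every colored block $B_\tau$ with $\tau\notin F$ has its color in $\Gamma_\tau$. For each admissible $F$, we grow a forest by the following branching process. A branch carries a set $\Omega$ of seeds and a \emph{weight}. Initially, $\Omega$ contains all seeds and the weight is $1$. For $\tau=1,\dots,T$:
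\begin{itemize}
\item If $\tau\notin F$, restrict $\Omega$ to the seeds with $a_\tau\in B_\tau$.
\item If $\tau\in F$, create a child labeled $a$ for every $a\in B_\tau$. In that child, multiply the weight by $\Pr[a_\tau=a\mid\Omega]$ and restrict $\Omega$ to the seeds with $a_\tau=a$.
\end{itemize}
After step $T$, create a leaf for every point $z$, multiplying the weight by $\Pr[o_j=z\mid\Omega]$. The nodes created first are the roots. We discard a branch as soon as $\Omega$ has probability zero or its weight falls below $1/R$, where
\[
 R=100\,m\,(T+1)^d\,(2/\theta)^d.
\]
The weights at any one depth sum to at most $1$, so at most $(d+1)R$ nodes remain.

This process is a valid procedure in the sense of Definition~\ref{def:scheme}. Indeed, each earlier probe of a seed in $\Omega$ goes to a frequent address, to $W_0$, or to a label on the current path. All these contents are available, so the next address of every such seed can be computed, and so can its final output.

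We say that $B$ \emph{finds $z$ under $(h,\Gamma)$} if the forest of some admissible $F$ has a leaf labeled $z$.

\subsubsection{Planting the Published Colors}
For the analysis, we define a variant $\Gamma^*$ of $\Gamma$. To obtain $\Gamma^*_\tau$, draw a fresh $\gamma$-sample of $[C]$. If $B_\tau$ is colored and $\tau\notin E$, add the color of $B_\tau$ to it.

\begin{lemma}\label{lm:finds}
With probability at least $0.81$, the context $B$ finds $y$ under $(h,\Gamma^*)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:couple} and Lemma~\ref{lm:special}, with probability at least $1-0.12-0.01-0.05=0.82$, we have $o_j=y$, no step is crowded, and $|E|\le d$. Call this event $\mathcal G$. On $\mathcal G$, the set $E$ is admissible for $B$ and $(h,\Gamma^*)$. It remains to show that the branch followed by the actual run is rarely discarded.

Fix $h$. For $F\subseteq[T]$, the \emph{$F$-trace} of a run consists of $B$, the addresses $(a_\tau)_{\tau\in F}$, and $o_j$. It specifies one branch of the process for $F$. Let $\Omega_\tau$ be the set of seeds on this branch just before step $\tau$; these are exactly the seeds that agree with the trace before that step. The probability of the trace therefore equals
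\begin{equation}\label{eq:factor}
 (\text{final weight of its branch})\cdot\prod_{\tau\notin F}\Pr[a_\tau\in B_\tau\mid\Omega_\tau].
\end{equation}

On $\mathcal G$, every $\tau\in E$ satisfies $\nu_\tau(a_\tau)\ge\theta/2$. So $a_\tau$ belongs to a sorted list of at most $2/\theta$ addresses that is determined by $(h,B_{<\tau},y)$. Fix a value $z$ of $y$, a set $F$ with $|F|\le d$, and a position in the list for each $\tau\in F$. There are at most $R/100$ such choices.

For one choice, consider the $F$-traces that have $o_j=z$ and take the chosen position in the list for $z$ at every $\tau\in F$. At the steps in $F$, such a trace is determined by its past. These traces thus form a tree that branches only at steps outside $F$, and their products over $\tau\notin F$ in~\eqref{eq:factor} sum to at most $1$. Hence those of final weight below $1/R$ have total probability at most $1/R$.

By a union bound, the probability that $\mathcal G$ holds and the $E$-trace has final weight below $1/R$ is at most $0.01$. Weights never increase along a branch, so on the rest of $\mathcal G$ the leaf $y$ is almost surely retained.
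\end{proof}

\begin{lemma}\label{lm:close}
The distributions of $(h,\Gamma^*,y)$ and $(h,\Gamma,y)$ are within total variation distance $0.01$.
\end{lemma}
\begin{proof}
Condition on $(h,y,B_{<\tau},\Gamma^*_{<\tau})$. The last component is a function of the first three and independent randomness, so $a_\tau$ still has distribution $\nu_\tau$. Let $x_c$ be the conditional probability that color $c$ is added at step $\tau$. Colors are not added at special steps, so $x_c<\theta$. Also, $\sum_cx_c\le1$. With respect to a $\gamma$-sample $\Gamma_\tau$, the conditional distribution of $\Gamma^*_\tau$ has density
\[
 1+\sum_{c\in[C]}x_c\left(\frac{\mathbf 1[c\in\Gamma_\tau]}{\gamma}-1\right).
\]
Its variance is at most $\sum_cx_c^2/\gamma\le\theta/\gamma$, which bounds the relative entropy in nats. By convexity, the bound remains valid when we stop conditioning on $B_{<\tau}$. By the chain rule, the total relative entropy is at most $T\theta/\gamma\le10^{-4}$. Pinsker's inequality completes the proof.
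\end{proof}

\subsubsection{Choosing the Advice}

\begin{proof}[Proof of Theorem~\ref{th:direct-sum}]
Given $(h,B,E)$, the variable $\Gamma^*$ is independent of $y$. The set $E$ can be written as a list with an end marker, so $H(E)\le(501t+1)\log(T+1)$. With~\eqref{eq:info}, we obtain
\[
 I(B;y\mid h,\Gamma^*)\le I(B;y\mid h)+I(\Gamma^*;y\mid h,B)\le I(B;y\mid h)+H(E)\le I_0,
\]
where $I_0=100t\log(2C)+(501t+1)\log(T+1)=O(t\log\Lambda)$. Let
\[
 \iota=\log\frac{\Pr[B\mid h,\Gamma^*,y]}{\Pr[B\mid h,\Gamma^*]},\qquad b=20(I_0+1),\qquad J=\lceil4\cdot2^b\rceil=\Lambda^{O(t)}.
\]
By Lemma~\ref{lm:info}(2), $\Pr[\iota>b]\le0.05$. Let $u=u(h,\Gamma^*,y)$ be the conditional probability that $B$ finds $y$ and $\iota\le b$. By Lemma~\ref{lm:finds}, $\E[u]\ge0.76$.

Given $(h,\Gamma^*)$, draw $J$ contexts from the conditional distribution of $B$, independently of each other and of $y$. Each finds $y$ with probability at least $2^{-b}u$. So at least one does with probability at least $1-e^{-4u}\ge0.98u$, which averages to more than $0.74$.

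Now apply the same rule to $(h,\Gamma)$, drawing no contexts if its value is impossible for $(h,\Gamma^*)$. By Lemma~\ref{lm:close}, $y$ is found with probability more than $0.73$. Here $y$ is uniform on $X\cap q$ and independent of $\xi=(h,\Gamma)$. For each $\xi$, fix a list of at most $J$ contexts that finds the most points of $X\cap q$. The expected fraction found then exceeds $2/3$.

The advice consists of $j$ and the descriptions of these contexts, so $A=O(JTCw)=\Lambda^{O(t)}w$. The forest is the disjoint union over all listed contexts and admissible sets. It has at most $J(T+1)^d(d+1)R=\Lambda^{O(t)}m$ nodes.
\end{proof}

\section{From Search Schemes to Sparse Graphs}\label{sec:graphs}

\begin{definition}[Layered instance]
A \emph{$(K,M)$-layered instance} consists of independent random points $X_0,\dots,X_{n-1}$, which are always distinct, and $K$ \emph{layers} of ranges. Each layer has at most $2n/M$ ranges, and each range contains at most $M$ points in expectation. Every possible point $x$ lies in exactly one range $q_\ell(x)$ of layer $\ell$.

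Let $G$ be a graph whose vertices are the ranges of all layers. We let $\spn_G(x)$ be the number of $g\in[1\dd K)$ such that $q_\ell(x)$ and $q_{\ell'}(x)$ are adjacent for some $\ell\le g<\ell'$. We say that $G$ \emph{predicts} $X$ if $\sum_i\spn_G(X_i)\ge nK/8$.
\end{definition}

\begin{theorem}\label{th:graphs}
Consider a $(K,M)$-layered instance and a search scheme with parameters $(16M,p,A,N,d)$, where
\begin{equation}\label{eq:params}
 K\ge24(14/p)^d,\qquad M\ge\frac{KA}{pw},\qquad N\ge M.
\end{equation}
There is a fixed family of at most $2^{32dpSw+1}$ graphs, each of maximum degree at most $D=2KN^2/(pM)$, such that with probability at least $1/28$ some graph in the family predicts $X$.
\end{theorem}
\begin{proof}
Let $W_1,\dots,W_d$ be $p$-samples of $[S]$, independent of each other and of $(X,\xi)$. We proceed in three steps.
\begin{enumerate}
\item \emph{The graph.} Call an address \emph{popular} if it occurs in the forests of more than $D_0=2KN/(pM)$ ranges. The forests have at most $2KnN/M$ nodes in total, so at most $pn$ addresses are popular. An address is \emph{known} if it is popular or belongs to $W_0\cup\dots\cup W_d$. A node is \emph{reached} if all its proper ancestors have known labels.

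Let $G$ join two ranges if their forests have reached nodes with the same label, and this label is either an unpopular address or a point lying in both ranges. Each node contributes at most $\max(D_0,K)=D_0$ neighbors. Hence the maximum degree is at most $ND_0=D$.

\item \emph{The graph often predicts $X$.} By independence, $\E|X\cap q_\ell(X_i)|\le M+1\le2M$. So this range has more than $16M$ points with probability at most $1/8$. With probability at least $1/2$, this happens for at most a quarter of the pairs $(i,\ell)$. Fix such an input $X$. Let $m_i$ be the number of layers $\ell$ for which $q_\ell(X_i)$ finds $X_i$. Then
\[
 \E_\xi\Bigl[\sum_im_i\Bigr]\ge\tfrac23\cdot\tfrac34\,nK=\tfrac12nK.
\]

Fix $\xi$ and $i$. For each of these $m_i$ layers, in order, choose a path from a root to a leaf labeled $X_i$. List its unpopular addresses, and pad the list to length $d$ with new symbols that occur nowhere else. For the analysis, extend $W_1,\dots,W_d$ to the new symbols. If two of the sequences meet, then the two paths contain reached nodes with the same unpopular address, or both leaves are reached. In either case, the two ranges are adjacent. Hence $\spn_G(X_i)$ is at least the number of bridged indices. By Lemma~\ref{lm:gaps},
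\[
 \E\Bigl[\sum_i\spn_G(X_i)\Bigr]\ge\tfrac38nK-3n(14/p)^d\ge\tfrac14nK.
\]
The sum is at most $nK$, so $G$ predicts $X$ with probability at least $1/7$.

\item \emph{The graph has a short description.} With probability at least $13/14$, the set $W_0\cup\dots\cup W_d$ has at most $14(d+1)pS$ elements. So, with probability at least $\frac12(\frac17-\frac1{14})=\frac1{28}$ over all choices, this bound holds and $G$ predicts $X$. Fix $\xi,W_1,\dots,W_d$ for which this probability over $X$ is still at least $1/28$.

Write down the contents of $W_0\cup\dots\cup W_d$, then all advice strings, and then the popular addresses with their contents. The first two parts have fixed lengths. This string determines all reached nodes, and hence $G$. By~\eqref{eq:params} and $n\le S$, its length is at most
\[
 14(d+1)pSw+\frac{2Kn}{M}A+2pnw\le32dpSw.
\]
The graphs arising from these strings form the required family.\qedhere
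\end{enumerate}
\end{proof}

\section{Lower Bounds for Range Sampling}\label{sec:bounds}

We now give two instances that no small family of sparse graphs can predict. In both search schemes of Section~\ref{sec:schemes}, the depth $d$ depends only on $t$, the advice length does not depend on $m$, and we may assume $N\ge m$. We can therefore choose $d$, $p$, $K$, and $M$ in this order.

\subsection{Rectangles}

\begin{proof}[Proof of Theorem~\ref{th:rect}]
Apply Theorem~\ref{th:direct-sum} with $p=1/(2^{13}ds)$, and let $K=\lceil24(14/p)^d\rceil=(2ts)^{O(t)}$. For $m=16M$, the degree bound in Theorem~\ref{th:graphs} is $D=MK\Lambda^{O(t)}$. We can thus choose a power of two $M=(2tt_0s)^{O(t)}$ such that~\eqref{eq:params} holds and $D\le M^2$. Let $\Delta=\lfloor(\log n)/K\rfloor$. We show that $\Delta<128\log M$. This implies
\[
 \log n<K(128\log M+1)\le(2ts)^{O(t)}\log(2t_0),
\]
as required. Suppose instead that $\Delta\ge128\log M$.

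\emph{The instance.} Let $X_i=(i,Y_i)$, where $Y_i$ consists of $K-1$ independent uniform digits in base $2^\Delta$. A range of layer $\ell$ restricts the first coordinate to an aligned interval of length $M2^{(\ell-1)\Delta}$, and it fixes the $\ell-1$ most significant digits of the second coordinate. Since $M2^{(K-1)\Delta}\le2^{K\Delta}\le n$, these are dyadic rectangles in $[0\dd n)^2$. Each layer has $n/M$ of them, and each contains $M$ points in expectation.

\emph{One graph.} Fix a graph $G$ of maximum degree at most $D\le2^{\Delta/2}$. Call an interval $[\ell\dd\ell')$ a \emph{hit} for $i$ if $q_\ell(X_i)$ and $q_{\ell'}(X_i)$ are adjacent. The digits of $Y_i$ before position $\ell$ determine $q_\ell(X_i)$. Different values of the digits in $[\ell\dd\ell')$ then give different ranges $q_{\ell'}(X_i)$. So, given the earlier digits, this interval is a hit with probability at most
\[
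 D\,2^{-(\ell'-\ell)\Delta}\le2^{-(\ell'-\ell)\Delta/2}.
\]
The event does not depend on later digits, so these bounds multiply over disjoint intervals and over different points.

The union of the hits for $i$ has size $\spn_G(X_i)$. A minimal subfamily with the same union splits into two classes of disjoint intervals, and one class covers at least half of the union. Hence, if $G$ predicts $X$, we can choose disjoint hits for each $i$ whose lengths sum to at least $nK/16$ over all $i$. There are at most $4^K$ families of disjoint intervals per point. Since $\Delta\ge128$ and $K\Delta\ge\frac12\log n$,
\[
 \Pr[G\text{ predicts }X]\le4^{nK}\,2^{-nK\Delta/32}\le2^{-nK\Delta/64}\le2^{-(n\log n)/128}.
\]

\emph{All graphs.} By the choice of $p$, the family from Theorem~\ref{th:graphs} has at most $2^{(n\log n)/256+1}$ members. The probability that one of them predicts $X$ is thus at most $2^{1-(n\log n)/256}<1/28$, a contradiction.
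\end{proof}

\subsection{Triangles}

\begin{proposition}\label{pr:strips}
Consider a sampler of overhead $s$ for triangles and $n$ points in $[0\dd n^2)^2$. Let $p=1/(64ds\log n)$, and let $M$ be a power of two. If a search scheme with parameters $(16M,p,A,N,d)$ and an integer $K$ satisfy~\eqref{eq:params}, then
\[
 K^3N^2/p\ \ge\ n/2^{15}.
\]
\end{proposition}
\begin{proof}
Suppose otherwise. Then $K,M\le n$. Let $X_i=(i,Y_i)$, where the $Y_i$ are independent and uniform in $[0\dd Kn)$. Layer $\ell\in[K]$ consists of the strips
\[
 \{(x,y): bKM\le y+\ell x\le(b+1)KM-1\},\qquad b\in[0\dd2n/M).
\]
Each strip contains the same grid points as some triangle: move its two boundary lines outwards by $1/2$, tilt them slightly so that they meet far to the right, and cut along $x=-1$. A given strip contains $X_i$ with probability at most $M/n$. This is therefore a $(K,M)$-layered instance.

If $(x,y)$ lies in given strips of layers $\ell\ne\ell'$, then $(\ell-\ell')x$ takes one of fewer than $2KM$ values. So the two strips share at most $2KM^2/n$ input points in expectation. A fixed graph $G$ of maximum degree $D=2KN^2/(pM)$ has at most $KnD/M$ edges. The expected number of points with $\spn_G(X_i)>0$ is therefore at most
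\[
 2K^2MD=4K^3N^2/p<n/2^{13}.
\]
If $G$ predicts $X$, then there are at least $n/8$ such points. The points are independent, so the Chernoff bound gives
\[
 \Pr[G\text{ predicts }X]\le(8e/2^{13})^{n/8}\le2^{-n}.
\]
The family from Theorem~\ref{th:graphs} has at most $2^{n/2+1}$ members. A union bound now contradicts that theorem.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:tri} and~\ref{th:online}]
Both claims are trivial for $t>\log n$, so assume $t\le\log n$. Take $p$ as in Proposition~\ref{pr:strips}. Let $K=\lceil24(14/p)^d\rceil=(s\log n)^{O(t)}$, and let $M$ be the least power of two that is at least $KA/(pw)$.
\begin{itemize}
\item For an arbitrary sampler, Theorem~\ref{th:direct-sum} gives $M,N\le(t_0s\log n)^{O(t)}$. The proposition then yields $(t_0s\log n)^{O(t)}\ge n$, which is Theorem~\ref{th:tri}.
\item For an online sampler, Proposition~\ref{pr:online} gives $N=O(tM)=O(t^2t_0K/p)$. Proposition~\ref{pr:strips} then yields $t_0^2(s\log n)^{O(t)}\ge n$, which is Theorem~\ref{th:online}.\qedhere
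\end{itemize}
\end{proof}

\subsection{Applications and Matching Upper Bounds}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
We treat the three claims in order.
\begin{enumerate}
\item Compute $m=|X\cap q|$ in $O(\log n)$ time using $O(n)$ additional words~\cite{Chaz88}. Suppose that $i$ distinct points have been returned so far. With probability $i/m$, return a uniform one of them; otherwise return the next point of the random order. This produces independent uniform samples, and Theorem~\ref{th:rect} applies.

\item The proof of Theorem~\ref{th:rect} uses only points $(i,Y_i)$ and dyadic rectangles. Write coordinates with $\log n$ bits, so that a rectangle is a pair $(u,v)$ of prefixes. Following Chien et al.~\cite{CHSTV15}, concatenate the strings $\mathrm{rev}(i)\,\#\,Y_i$, where $\mathrm{rev}$ denotes reversal. The occurrences of $\mathrm{rev}(u)\,\#\,v$ correspond bijectively to the points in the rectangle. The position of an occurrence determines $i$, and an additional array gives $Y_i$.

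To obtain a binary text, use the alphabet mapping of~\cite{KK26}, which replaces $0,1,\#$ by $1110000$, $1110010$, $1110100$. The factor $111$ occurs only at the start of a codeword, so no new occurrences appear. The text has length $\Theta(n\log n)$ and the patterns have length $O(\log n)$. The claim follows from Theorem~\ref{th:rect}.

\item The proof of Proposition~\ref{pr:strips} uses only strips, which have the form $(y+\ell x-c)^2\le r^2$. Each is a halfspace in the coordinates $(x,y,x^2,xy,y^2)$.\qedhere
\end{enumerate}
\end{proof}

The upper bounds quoted in the introduction follow from known structures.

\begin{proposition}\label{pr:upper}
With $w=\Theta(\log n)$, there are exact online samplers
\begin{enumerate}
\item for rectangles, with $O(sn)$ words, $t_0=O(\log n)$, and $t=O(1+\log\log n/\log s)$, for every $s\ge(\log\log n)^2$;
\item for triangles, with $O(n)$ words, $t_0=O(\sqrt n)$, and $t=O(1)$.
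\end{enumerate}
\end{proposition}
\begin{proof}
A compressed range tree uses $O(n)$ words and, in $O(\log n)$ time, partitions $X\cap q$ into $O(\log n)$ intervals of its node lists~\cite{Chaz88}. For each sample, choose a uniform position in the union of these intervals. For every $2\le\beta\le\log^\epsilon n$, ball inheritance converts a position into a point in $O(\log_\beta\log n)$ time using $O(n\beta\log\log n)$ words~\cite{CLP11}. Taking $\beta=\min(\sqrt s,\log^\epsilon n)$ proves the first claim.

A partition tree of linear size splits the points of any triangle into $O(\sqrt n)$ subtrees in $O(\sqrt n)$ time~\cite{Chan12}. If the points are stored in leaf order, these subtrees are intervals of an array. Each sample is then obtained by reading a uniform position in their union.
\end{proof}

\end{document}
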